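\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{q}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{exples*}{Examples}
\theoremstyle{remark}
\newtheorem*{Rmk}{Remark}
\newtheorem*{Rmks}{Remarks}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{claim}{Claim}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\om{\omega}
\newcommand\eps{\varepsilon}
\newcommand\de{\delta}
\newcommand\ga{\gamma}
\renewcommand\phi{\varphi}
\newcommand\x{\times}
\newcommand\sub{\subseteq}
\newcommand\id{\operatorname{id}}
\newcommand\supp{\operatorname{supp}}
\newcommand\Int{\operatorname{Int}}
\newcommand\Ham{\operatorname{Ham}_c}
\newcommand\Hamb{\overline{\operatorname{Ham}}}
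\newcommand\E{\mathcal{E}}
\newcommand\PP{\mathcal{P}}

\begin{document}

\title[$C^0$-flexibility from codimension three on]{$C^0$-symplectic flexibility for nowhere coisotropic submanifolds of codimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We call an embedding into a symplectic manifold nowhere coisotropic iff no tangent space of its image is coisotropic. We show that two embeddings of a compact manifold of codimension at least three differ by a Hamiltonian homeomorphism if they are isotopic through nowhere coisotropic embeddings. For all non-coisotropic submanifolds of these codimensions this answers the Eliashberg--Gromov question of Buhovsky and Opshtein. It includes codimension three, which lies between their rigid and their flexible case.

Below the middle dimension we prove that a homeomorphism between compact submanifolds extends to a Hamiltonian homeomorphism iff it is homotopic to the inclusion. The dimension bounds in both results are sharp. The proofs loosely resemble the method of folding and perturbing of Guggisberg and Ziltener.
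\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Main results and an application regarding negligible sets}\label{sec:main}

Let $(M,\om)$ be a connected symplectic manifold without boundary, of dimension $2n\geq4$. A \emph{symplectic homeomorphism} is a homeomorphism that is a uniform limit of symplectomorphisms. By the theorem of Eliashberg and Gromov, it preserves $\om$ if it is a diffeomorphism. In \cite{BO1} L.~Buhovsky and E.~Opshtein asked what remains of this theorem if the map is smooth only along a submanifold.

\begin{q}[Eliashberg--Gromov rigidity for submanifolds]\label{q:EG}
Let $h$ be a symplectic homeomorphism whose restriction to a submanifold $N$ is a smooth embedding. Under which conditions does it follow that $(h|_N)^*\om=\om|_N$?
\end{q}

Where rigidity fails, one would like to know the extent of the failure.

\begin{q}[extension problem]\label{q:ext}
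Which embeddings of $N$ into $M$ are restrictions of symplectic homeomorphisms?
\end{q}

We fix a Riemannian distance function $d$ on $M$. For maps $F,G$ from a set to $M$ we write $d(F,G):=\sup_xd(F(x),G(x))$. For an open set $U\sub M$ we denote by $\Ham(U)$ the group of time-1 maps of Hamiltonians with compact support in $[0,1]\x U$.

\begin{defi}[Hamiltonian homeomorphism]
For a relatively compact open set $U\sub M$ we denote by $\Hamb(U)$ the group of those homeomorphisms of $M$ that are uniform limits of elements of $\Ham(U)$. We call the elements of these groups \emph{Hamiltonian homeomorphisms}.
\end{defi}

\subsection*{Flexibility of nowhere coisotropic submanifolds}

Symplectic homeomorphisms are known to be rigid along coisotropic submanifolds \cite{HLS} and along symplectic submanifolds of codimension two \cite{BO1}. They can shrink a symplectic $2$-disc of codimension four \cite{BO1} and can map it to an isotropic disc \cite{BO2}. Products of these examples give further ones, all of codimension at least four. To our knowledge, Question \ref{q:EG} has been open in codimension three, and no general answer to Question \ref{q:ext} has been given in higher codimension.

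Our first main result says that outside the two rigid situations the form $\om|_N$ imposes no constraint.

\begin{defi}[nowhere coisotropic embedding]
We call a smooth embedding $g:N\to M$ \emph{nowhere coisotropic} iff there is no $p\in N$ for which $dg(T_pN)$ is a coisotropic subspace.
\end{defi}

This is an open condition on tangent spaces. It allows the rank of $g^*\om$ to vary, and it is automatic if $\dim N<n$.

\begin{thm}[flexibility from codimension three on]\label{thm:flex}
Let $N$ be a manifold of dimension at most $2n-3$ and $g_t:N\to M$, $t\in[0,1]$, a smooth isotopy of nowhere coisotropic embeddings. Assume one of the following:
\begin{enumerate}[(a)]
\item\label{flex:open} $N$ has no boundary, and $g_t$ is independent of $t$ outside a compact set $A\sub N$.
\item\label{flex:bdry} $A:=N$ is compact, possibly with boundary.
\end{enumerate}
Let $U$ be a relatively compact open set containing $\bigcup_tg_t(A)$. Then there exists $h\in\Hamb(U)$, such that
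\[h\circ g_0=g_1.\]
\end{thm}

\begin{exples*}
\begin{enumerate}[(i)]
\item There is a Hamiltonian homeomorphism of $\C^3$ that satisfies
\[h(z,x,0)=(z/2,x,0),\qquad\forall\,|z|\leq1,\ x\in[0,1].\]
It squeezes a submanifold of codimension three.
\item Let $N$ be a closed symplectic submanifold of codimension at least four. Every diffeomorphism of $N$ that is smoothly isotopic to the identity extends to a Hamiltonian homeomorphism of $M$.
\end{enumerate}
\end{exples*}

Question \ref{q:EG} is vacuous if $\dim N\leq1$. In higher dimensions we obtain the following answer.

\begin{cor}[failure of Eliashberg--Gromov rigidity]\label{cor:EG}
Let $N\sub M$ be a submanifold without boundary that is not coisotropic and satisfies $2\leq\dim N\leq2n-3$. Then there is a Hamiltonian homeomorphism $h$, such that $h|_N$ is a smooth embedding and $(h|_N)^*\om\neq\om|_N$.
\end{cor}

Theorem \ref{thm:flex} also yields a Darboux theorem for submanifolds that needs no assumption on the rank of the restricted form.

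\begin{cor}[local $C^0$-normal form]\label{cor:germ}
For $i=0,1$ let $N_i\sub\R^{2n}$ be a submanifold without boundary, of dimension $k\leq2n-3$, and $p_i\in N_i$ a point at which the tangent space is not coisotropic. Then some Hamiltonian homeomorphism maps $p_0$ to $p_1$ and a neighbourhood of $p_0$ in $N_0$ onto a neighbourhood of $p_1$ in $N_1$.
\end{cor}

\begin{Rmks}[sharpness, scope]
\begin{enumerate}[(i)]
\item The embeddings in Theorem \ref{thm:flex} cannot be allowed to be coisotropic. A coisotropic disc of codimension at least three is isotopic to a nowhere coisotropic one. By Theorem \ref{thm:HLS} below no symplectic homeomorphism maps the first disc to the second.
\item The bound $2n-3$ cannot be replaced by $2n-2$. Shrinking a symplectic ball of codimension two is an isotopy of nowhere coisotropic embeddings, but by \cite{BO1} a symplectic homeomorphism cannot squeeze such a submanifold.
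\item We prove nothing new about Question \ref{q:EG} for coisotropic submanifolds or in codimension two.
\end{enumerate}
\end{Rmks}

The plan of the proof loosely resembles that of the squeezing theorem of Y.~Guggisberg and F.~Ziltener \cite{GZ}. They compress a small set by a symplectic fold, accept the defect that the fold creates, remove it by a small perturbation, and iterate. Their defect is a self-intersection, and a dimension count provides the room for the perturbation.

Our fold is a \emph{coil}. It winds $N$ tightly around a symplectic hypersurface and thereby imitates a non-symplectic motion of $N$, up to a small error. We then want to correct this error by an ambient map that is itself $C^0$-small. To this end we cut the correction into a bounded number of steps, each of which takes place in a disjoint union of small sets. The defect of these cut-offs is that they may create coisotropic tangent spaces. A small and fast perturbation removes the defect, and it is here that we need codimension at least three (Lemma \ref{le:graph}). We iterate, correcting $g_0$ and $g_1$ in turn. This makes the maps and their inverses converge.

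\subsection*{Extension of homeomorphisms below the middle dimension}

Our second main result answers Question \ref{q:ext} for Hamiltonian homeomorphisms and submanifolds of dimension less than $n$, even for maps that are merely continuous. We call a compact subset of $M$ \emph{subcritical} iff it is contained in a smooth submanifold of dimension less than $n$. The \emph{tracks} of a homotopy $\Gamma:K\x[0,1]\to M$ are the sets $\Gamma(\{p\}\x[0,1])$.

\begin{thm}[extension from subcritical sets]\label{thm:sub}
Let $f:K_0\to K_1$ be a homeomorphism between subcritical sets, $\Gamma$ a homotopy in $M$ from the inclusion of $K_0$ to $f$, and $U$ a relatively compact open set containing the image of $\Gamma$. Then $f$ extends to some $h\in\Hamb(U)$. If every track of $\Gamma$ has diameter less than $\eps$, then we can achieve that $d(h,\id)\leq4n\eps$.
\end{thm}

Conversely, every Hamiltonian homeomorphism is homotopic to the identity, because it is uniformly close to a Hamiltonian diffeomorphism. Hence the homotopy class of $f$ is the only obstruction. By Theorem \ref{thm:HLS} the result fails for a Lagrangian disc, so the bound on the dimension is sharp.

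\begin{exples*}
\begin{enumerate}[(i)]
\item A Hamiltonian homeomorphism of $\R^{2n}$ can map a symplectic disc of dimension $2j>0$ onto an isotropic disc iff $2j<n$.
\item A Hamiltonian homeomorphism of $\R^{16}$ can map the isotropic round $7$-sphere onto any smoothly embedded exotic $7$-sphere.
\end{enumerate}
\end{exples*}

In the proof of Theorem \ref{thm:sub} the defect is a self-intersection, as in \cite{GZ}, namely one of the homotopy $\Gamma$. The displacement theorem of \cite{GZ} also shows that the extension can leave a fractal set untouched. As in that article, we call a set \emph{$s$-negligible} iff its $s$-dimensional Hausdorff measure is zero.

\begin{cor}[extension relative to a negligible set]\label{cor:negl}
Let $Z\sub\R^{2n}$ be closed and $n$-negligible. Every homeomorphism between two subcritical subsets of $\R^{2n}\setminus Z$ extends to a Hamiltonian homeomorphism of $\R^{2n}$ that is the identity near $Z$.
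\end{cor}

\subsection*{Philosophical conclusion}

In smooth symplectic geometry a submanifold carries a local invariant, its restricted $2$-form. In $C^0$-symplectic geometry, from codimension three on, nothing of this invariant survives at the points where the submanifold is not coisotropic. Below the middle dimension the smooth structure of the submanifold is lost as well.

\subsection*{Organization of this article}

Section \ref{sec:rel} describes earlier results and the origin of the techniques. Section \ref{sec:proofs} contains the proofs of the two theorems and the three corollaries. An elementary factorization lemma is proved in Appendix \ref{sec:fact}.

\section{Related results}\label{sec:rel}

\subsection*{Results related to Theorem \ref{thm:flex}}

The basic rigidity result is due to V.~Humili\`ere, R.~Leclercq, and S.~Seyfaddini. It extends work of F.~Laudenbach and J.-C.~Sikorav \cite{LS} on Lagrangians and of E.~Opshtein \cite{Op} on hypersurfaces. We use it only to discuss sharpness.

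\begin{thm}[coisotropic rigidity, \cite{HLS}]\label{thm:HLS}
If a symplectic homeomorphism maps a coisotropic submanifold onto a smooth submanifold, then the image is coisotropic, and characteristic leaves are mapped to characteristic leaves.
\end{thm}

The work closest to ours is that of Buhovsky and Opshtein. In \cite{BO1} they construct a symplectic homeomorphism of $\C^3$ that rescales a disc in $\C\x\{0\}$, and they prove that such squeezing is impossible in codimension two. In \cite{BO2} they construct a symplectic homeomorphism of $\C^3$ that maps a symplectic $2$-disc to an isotropic one. These maps are infinite compositions of Hamiltonian diffeomorphisms, which are supplied by quantitative h-principles for symplectic $2$-discs and for subcritical isotropic discs. We follow this strategy. Our quantitative h-principle (Lemma \ref{le:small}) holds for every nowhere coisotropic submanifold of codimension at least three, in particular far outside the range of general position.

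Coils go back to J.~Nash's twists, and to M.~Gromov's isosymplectic embedding theorem \cite{Gro} in the symplectic setting. We claim no novelty for the fact that they \emph{approximate} non-symplectic motions. The fast perturbation in Lemma \ref{le:graph} is an explicit instance of convex integration \cite{Gro}. Controlling a map and its inverse in turn, as in Lemma \ref{le:alt}, is a classical device in geometric topology.

\subsection*{Results related to Theorem \ref{thm:sub}}

A quantitative h-principle for curves underlies the $C^0$-counterexample to the Arnold conjecture of L.~Buhovsky, V.~Humili\`ere, and S.~Seyfaddini \cite{BHS}. M.~Stoki\'c \cite{Sto} proved a contact analogue of the h-principle in \cite{BO2}. We take from \cite{BO1,BO2} the idea of bounding the size of an isotopy by putting its trace in general position.

Guggisberg and Ziltener \cite{GZ} proved that every bounded, countably $n$-rectifiable, $n$-negligible subset of $\R^{2n}$ admits an injective symplectic map into an arbitrarily small ball. Their maps are defined only near the set, and their values are not prescribed. The tool behind their result is the following theorem, which we use for Corollary \ref{cor:negl}.

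\begin{thm}[displacement by translations, \cite{GZ}]\label{thm:GZ}
Let $T\sub\R^{2n}$ be countably $m$-rectifiable and $Z\sub\R^{2n}$ be $(2n-m)$-negligible. There is a vector $v$, such that $(T+tv)\cap Z=\emptyset$ for almost every $t\in\R$.
\end{thm}

\section{Proofs of the main results}\label{sec:proofs}

We often write compositions as products. We use the convention $\iota_{X_H}\om=-dH$ and denote the flow of $X_H$ by $\phi_H^t$. On $\C$ the flow of $|w|^2/2$ is then $w\mapsto e^{it}w$, and that of $-\operatorname{Im}w$ is $w\mapsto w+t$. We will repeatedly use that every subspace of a non-coisotropic subspace is non-coisotropic.

\subsection*{Proof of Theorem \ref{thm:flex}}

We need two lemmas. The first one turns small approximate solutions into an exact solution. Let $U\sub M$ be relatively compact and open.

\begin{lemma}[alternating corrections]\label{le:alt}
Let $X$ be a set. For every $\eps>0$ let $\PP_\eps$ be a set of pairs of maps $X\to M$. Assume that every $(F,G)\in\PP_\eps$ has the following properties:
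\begin{enumerate}[(a)]
\item\label{alt:a} $d(F,G)\leq\eps$.
\item\label{alt:b} For every $\de>0$ there is $\phi\in\Ham(U)$, such that $d(\phi,\id)\leq\eps$ and $(G,\phi F)\in\PP_\de$.
\end{enumerate}
Then for every $(F,G)\in\PP_\eps$ there is $h\in\Hamb(U)$, such that $hF=G$ and $d(h,\id)\leq2\eps$.
\end{lemma}

The second lemma involves a distance that is adapted to ambient control. Let $N$ be a manifold without boundary, of dimension $k\leq2n-3$. We denote by $\E$ the set of nowhere coisotropic embeddings $N\to M$.

\begin{defi}[link, chain distance]\label{def:chain}
Let $O\sub U$ be open. An \emph{isotopy within $O$} is a smooth isotopy $(\ga_s)_{s\in[0,1]}$ in $\E$ for which there is a compact set $A\sub N$, such that $\ga_s$ is independent of $s$ outside $A$ and $\ga_s(A)\sub O$ for all $s$. We call it a \emph{link of size $\eps$} iff $O$ can be chosen such that each of its connected components has diameter at most $\eps$.

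For $g,g'\in\E$ we define $D(g,g')\in[0,\infty]$ to be the infimum of the sums of the sizes, taken over all finite chains of links that lead from $g$ to $g'$.
\end{defi}

The function $D$ is symmetric, vanishes on the diagonal, and satisfies the triangle inequality. For every $\phi\in\Ham(U)$ we have
\begin{equation}\label{eq:D}
d(g,g')\leq D(g,g'),\qquad D(\phi g,\phi g')\leq\operatorname{Lip}(\phi)\,D(g,g').
\end{equation}

\begin{lemma}[quantitative h-principle]\label{le:small}
Let $g,g'\in\E$ satisfy $D(g,g')<\eps$. For every $\de>0$ there is $\phi\in\Ham(U)$, such that
\[d(\phi,\id)<\eps,\qquad D(\phi g,g')<\de.\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:flex}]
Assume (\ref{flex:open}). By \eqref{eq:D} and Lemma \ref{le:small} the sets
\[\PP_\eps:=\big\{(g,g')\in\E\x\E\,\big|\,D(g,g')<\eps\big\}\]
satisfy the hypotheses of Lemma \ref{le:alt}. The isotopy $(g_t)$ is a link of size $\operatorname{diam}U$. Hence $D(g_0,g_1)<\infty$, and Lemma \ref{le:alt} provides $h$.

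Assume (\ref{flex:bdry}). Attaching a short collar, we extend $(g_t)$ to an isotopy of nowhere coisotropic embeddings $N^+\to U$, where $N^+$ is compact and $N\sub\Int N^+$. We choose $\chi\in C_c^\infty(\Int N^+,[0,1])$ with $\chi=1$ on $N$. For a fine enough subdivision $0=t_0<\cdots<t_l=1$ each of the isotopies
\[p\mapsto g_{t_i+s\chi(p)(t_{i+1}-t_i)}(p),\qquad s\in[0,1],\]
is so $C^1$-close to $g_{t_i}$ that it consists of nowhere coisotropic embeddings. Case (\ref{flex:open}), applied to $\Int N^+$, gives $h_i\in\Hamb(U)$ with $h_ig_{t_i}=g_{t_{i+1}}$ on $N$. We set $h:=h_{l-1}\cdots h_0$. This proves Theorem \ref{thm:flex}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:alt}]
We set $F_0:=F$, $F_1:=G$, $\eps_0:=\eps$, and $C_{-2}:=C_{-1}:=\id$. Let $j\geq0$, and assume that $(F_j,F_{j+1})\in\PP_{\eps_j}$ and $C_{j-2},C_{j-1}\in\Ham(U)$ have been constructed. Since $C_{j-1}^{-1}$ is uniformly continuous, there is $\eps_{j+1}\in(0,\eps_j/4]$, such that the following holds for $i=j+1$:
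\begin{equation}\label{eq:modulus}
d(x,y)\leq3\eps_i\quad\Longrightarrow\quad d\big(C_{i-2}^{-1}(x),C_{i-2}^{-1}(y)\big)\leq2^{-i-1}\eps.
\end{equation}
By (\ref{alt:b}) there is $\phi_j\in\Ham(U)$ with $d(\phi_j,\id)\leq\eps_j$ and $(F_{j+1},\phi_jF_j)\in\PP_{\eps_{j+1}}$. We complete the recursion by setting
\[F_{j+2}:=\phi_jF_j,\qquad C_j:=\phi_jC_{j-2}.\]

We define $u_j:=C_{j-1}^{-1}C_j$. For $j\geq2$ we have
\begin{align*}
u_j&=C_{j-3}^{-1}\,\phi_{j-1}^{-1}\phi_j\,C_{j-2},& u_{j-1}^{-1}&=C_{j-3}^{-1}\,\phi_{j-1}^{-1}\,C_{j-2},\\
u_j^{-1}&=C_{j-2}^{-1}\,\phi_j^{-1}\,C_{j-1},& u_{j-1}&=C_{j-2}^{-1}\,C_{j-1}.
\end{align*}
Furthermore, $d\big(\phi_{j-1}^{-1}\phi_j,\phi_{j-1}^{-1}\big)\leq2\eps_{j-1}+\eps_j\leq3\eps_{j-1}$. Hence \eqref{eq:modulus} with $i=j-1$ and $i=j$ implies that
\[d\big(u_j,u_{j-1}^{-1}\big)\leq2^{-j}\eps,\qquad d\big(u_j^{-1},u_{j-1}\big)\leq2^{-j}\eps.\]
We define $h_j:=u_j$ for even $j$ and $h_j:=u_j^{-1}$ for odd $j$. It follows that
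\[d(h_j,h_{j-1})\leq2^{-j}\eps,\qquad d\big(h_j^{-1},h_{j-1}^{-1}\big)\leq2^{-j}\eps,\qquad\forall j\geq2.\]
Since $\overline U$ is compact, both $(h_j)$ and $(h_j^{-1})$ converge uniformly. The limits are continuous and inverse to each other. Hence $h:=\lim h_j$ lies in $\Hamb(U)$. As $h_1=\phi_1^{-1}\phi_0$, we have $d(h,\id)\leq\eps+\eps/4+\eps/2\leq2\eps$.

For even $j$ we have $F_{j+2}=C_jF$ and $F_{j+1}=C_{j-1}G$. By (\ref{alt:a}) the distance between these maps is at most $\eps_{j+1}$. Therefore \eqref{eq:modulus} with $i=j+1$ gives $d(h_jF,G)\leq2^{-j-2}\eps$. Thus $hF=G$. This proves Lemma \ref{le:alt}.
\end{proof}

Lemma \ref{le:small} follows from the next result, which contains no bound on $d(\phi,\id)$.

\begin{prop}[approximation in the chain distance]\label{prop:approx}
Let $O\sub U$ be open and $(g_t)$ an isotopy within $O$. For every $\de>0$ there is $\phi\in\Ham(O)$, such that $D(\phi g_0,g_1)<\de$.
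\end{prop}

\begin{proof}[Proof of Lemma \ref{le:small}]
We choose embeddings $g=g^0,\ldots,g^l=g'$, open sets $O_i\sub U$, and numbers $\eps_i$ with $\sum_i\eps_i<\eps$, such that $g^{i-1}$ and $g^i$ are isotopic within $O_i$ and the components of $O_i$ have diameter at most $\eps_i$. Using Proposition \ref{prop:approx}, we choose $\phi_i\in\Ham(O_i)$ in the order $i=l,\ldots,1$, such that
\[\operatorname{Lip}(\phi_l\cdots\phi_{i+1})\,D(\phi_ig^{i-1},g^i)<\de/l.\]
By \eqref{eq:D} and the triangle inequality the map $\phi:=\phi_l\cdots\phi_1$ satisfies $D(\phi g,g')<\de$. Since $\phi_i$ preserves each component of $O_i$, we have $d(\phi_i,\id)\leq\eps_i$. Hence $d(\phi,\id)<\eps$.
\end{proof}

\subsection*{Proof of Proposition \ref{prop:approx}}

We fix $O$. For $\ga,\ga'\in\E$ we write $\ga\sim\ga'$ iff for every $\de>0$ there are $\phi,\phi'\in\Ham(O)$, such that
\[D(\phi\ga,\ga')<\de,\qquad D(\phi'\ga',\ga)<\de.\]
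This relation is transitive. As in the preceding proof, this follows from \eqref{eq:D} by choosing the second of two approximating maps first. Hence $\sim$ is an equivalence relation. We have $\ga\sim\theta\ga$ for every $\theta\in\Ham(O)$.

We will reduce the proposition to motions inside a symplectic hypersurface. Consider the following situation:
\begin{equation}\label{eq:flag}
\begin{minipage}{0.85\textwidth}
$Q\sub O$ is open, $S\sub Q$ is a symplectic submanifold of codimension two, $\Sigma\sub S$ is a hypersurface, and $\ga\in\E$ satisfies $\ga(N)\cap Q\sub\Sigma$. The sets $S$, $\Sigma$, and $\ga(N)\cap Q$ are closed in $Q$.
\end{minipage}
\end{equation}
For a compactly supported diffeomorphism $\psi$ of $S$ we denote by $\psi\cdot\ga$ the embedding that equals $\psi\circ\ga$ on $\ga^{-1}(Q)$ and $\ga$ elsewhere. It lies in $\E$, since the tangent spaces of $S$ are not coisotropic. It satisfies \eqref{eq:flag} with $\Sigma$ replaced by $\psi(\Sigma)$.

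\begin{lemma}[tangential isotopies]\label{le:tang}
Assume \eqref{eq:flag}. Let $(\psi_s)_{s\in[0,1]}$ be a compactly supported smooth isotopy of $S$ with $\psi_0=\id$. Then $\ga\sim\psi_1\cdot\ga$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:approx}]
Let $A$ be a compact set for $(g_t)$ as in Definition \ref{def:chain}. We fix $t_0\in[0,1]$ and write $g:=g_{t_0}$. Since $[0,1]$ is connected, it suffices to show that $g_t\sim g$ for all $t$ near $t_0$.

\begin{claim}\label{claim:local}
Every $p\in A$ has a compact neighbourhood $P\sub N$ with the following property. Let $(\ga_s)_{s\in[0,1]}$ be a smooth family of maps $N\to M$ that agree with $g$ outside $A$, are independent of $s$ outside $P$, and are sufficiently $C^1$-close to $g$. Then $\ga_0\sim\ga_1$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:local}]
Being small compactly supported perturbations of $g$, the maps $\ga_s$ lie in $\E$. The symplectic complement of $dg(T_pN)$ is not isotropic, so it contains a symplectic plane. Hence $dg(T_pN)$ lies in a symplectic subspace of codimension two. It follows that there are smooth, not necessarily symplectic, coordinates
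\[(u,v,w)\in\R^k\x\R^{2n-2-k}\x\R^2\]
centred at $g(p)$, with the following properties. The cube $[-2,2]^{2n}$ lies in $O$, the set $g(N)$ meets it in $\{v=0,w=0\}$, and $\{w=0\}$ is symplectic there. We set
\[Q:=(-1,1)^{2n},\qquad P:=g^{-1}\big([-\tfrac12,\tfrac12]^{2n}\big).\]
If the $\ga_s$ are close enough to $g$, then $\ga_s(P)\sub Q$, and $\ga_s(N)\cap Q$ is the graph of a $C^1$-small map $u\mapsto(v_s(u),w_s(u))$ on $(-1,1)^k$. This map is independent of $s$ outside $[-\frac34,\frac34]^k$.

We fix a function $\beta$ with compact support in $(-1,1)^{2n-2-k}$ that equals $1$ near $0$, and define
\[S_s:=\big\{(u,v,w)\in Q\,\big|\,w=w_0(u)+\beta(v)\big(w_s(u)-w_0(u)\big)\big\}.\]
If the $\ga_s$ are close enough to $g$, then $S_s$ is symplectic and contains $\ga_s(N)\cap Q$. It is closed in $Q$ and independent of $s$ outside a compact subset of $Q$.

Let $Y_s$ be the component of the velocity of the family $(S_s)$ in the symplectic complement of $TS_s$. The form $\iota_{Y_s}\om$ vanishes on $TS_s$. Hence along $S_s$ it equals $-dH_s$ for a function $H_s$ that vanishes on $S_s$. We can choose $H$ to be smooth, with compact support in $[0,1]\x Q$. Its flow $(\theta_s)$ satisfies $\theta_s(S_0)=S_s$.

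The set $N':=\ga_s^{-1}(Q)$ does not depend on $s$. The maps $\theta_s^{-1}\ga_s:N'\to S_0$ are proper embeddings that are independent of $s$ outside a compact set. By the isotopy extension theorem there is a compactly supported isotopy $(\psi_s)$ of $S_0$, such that $\psi_0=\id$ and
\[\theta_s^{-1}\ga_s=\psi_s\cdot\ga_0.\]
Since $k\leq2n-3$, the variable $v$ has a first component $v^1$. Condition \eqref{eq:flag} holds with $S:=S_0$, $\Sigma:=S_0\cap\{v^1=v_0^1(u)\}$, and $\ga:=\ga_0$. Lemma \ref{le:tang} therefore gives $\ga_0\sim\theta_1^{-1}\ga_1\sim\ga_1$. This proves Claim \ref{claim:local}.
\end{proof}

We choose smooth functions $\rho_1,\ldots,\rho_l\geq0$ on $N$, each supported in a set $P$ as in Claim \ref{claim:local}, whose sum is at most $1$ and equals $1$ on $A$. For $t$ near $t_0$ the claim applies to each of the families
\[p\mapsto g_{t_0+(t-t_0)(\rho_1+\cdots+\rho_{i-1}+s\rho_i)(p)}(p),\qquad s\in[0,1].\]
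Together they lead from $g$ to $g_t$. Hence $g\sim g_t$. This proves Proposition \ref{prop:approx}.
\end{proof}

The proof of Lemma \ref{le:tang} has three ingredients. By a \emph{box} we mean a product of bounded open intervals in $\R^{2n-2}$. We denote the standard forms on a box $B$ and on $\C$ by $\om_B$ and $\om_\C$.

\begin{defi}[slide]
A \emph{slide} of a box $B$ is a diffeomorphism $\Psi$ of $B$ of the form
\[\Psi(q)=\phi_\xi^{\sigma a(q)^2/2}(q),\]
where $\xi,a\in C_c^\infty(B,\R)$ and $\sigma\in\{1,-1\}$. We call $(\xi,a,\sigma)$ the \emph{data} of $\Psi$.
\end{defi}

Slides need not be symplectic. We have $\xi\circ\Psi=\xi$, and $\Psi^{-1}$ is a slide with data $(\xi,a\circ\Psi^{-1},-\sigma)$.

\begin{lemma}[factorization into slides]\label{le:fact}
Let $S$ be a symplectic manifold of dimension $2n-2$ and $(\psi_s)$ a compactly supported smooth isotopy of $S$ with $\psi_0=\id$. Consider finitely many Darboux boxes in $S$ that cover its support. For $s$ near $0$ we can write
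\[\psi_s=\Psi_l^s\circ\cdots\circ\Psi_1^s,\]
where $\Psi_i^s$ is a slide of one of the boxes, with data $(\xi_i,a_i^s,\sigma_i)$. Here $l$, the box, $\xi_i$, and $\sigma_i$ are independent of $s$, and $(a_i^s)^2\to0$ in $C^1$ as $s\to0$.
\end{lemma}

We prove this lemma in Appendix \ref{sec:fact}. The second ingredient is the fold. Let $\Delta\sub\C$ be an open disc centred at $0$.

\begin{lemma}[coil]\label{le:coil}
Let $\Psi$ be a slide of $B$ with data $(\xi,a,\sigma)$. For $r>0$ we define
\[f_r:=r\,(a\circ\Psi^{-1})\,e^{i\sigma\xi/r^2}:B\to\C.\]
For every small enough $r$ there is $\Theta_r\in\Ham(B\x\Delta)$, such that
\begin{equation}\label{eq:coil}
\Theta_r(q,0)=\big(\Psi(q),f_r(\Psi(q))\big),\qquad\forall q\in B.
\end{equation}
Furthermore,
\begin{equation}\label{eq:area}
f_r^*\om_\C=\tfrac\sigma2\,d\big((a\circ\Psi^{-1})^2\big)\wedge d\xi.
\end{equation}
\end{lemma}

The third ingredient is the perturbation. We identify $B\x\Delta$ with a subset of $U$ via a symplectic chart that is defined near its closure. Let $\Sigma$ be a hypersurface that is closed in $B$. Let $x:B\to\R$ be a smooth function, such that
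\begin{equation}\label{eq:x}
dx\textrm{ is nonzero on every characteristic line }\ker\big(\om_B|_{T_q\Sigma}\big),\ q\in\Sigma.
\end{equation}
Then $\om_B$ is nondegenerate on the hyperplane field $T\Sigma\cap\ker dx$ of $\Sigma$. Let $\ga\in\E$ be such that $\ga(N)\cap(B\x\Delta)$ is a closed subset of $\Sigma\x\{0\}$. For a compactly supported smooth map $f:B\to\Delta$ we define the embedding
\[\ga^f(p):=\begin{cases}(q,f(q)),&\textrm{if }\ga(p)=(q,0)\in B\x\Delta,\\ \ga(p),&\textrm{otherwise.}\end{cases}\]

\begin{lemma}[chain distance of a low graph]\label{le:graph}
Let $r>0$ be such that $|f|\leq r$ and $\{|w|\leq3r\}\sub\Delta$. Assume that
\begin{equation}\label{eq:nondeg}
\om_B+f^*\om_\C\textrm{ is nondegenerate on }T\Sigma\cap\ker dx.
\end{equation}
Then $\ga^f\in\E$ and $D(\ga,\ga^f)\leq Cr$, where $C$ depends only on $n$ and the chart.
\end{lemma}

The point is that $C$ does not depend on the derivatives of $f$.

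\begin{proof}[Proof of Lemma \ref{le:tang}]
It suffices to show that the equivalence class of $\psi_s\cdot\ga$ is constant near each $s_0\in[0,1]$. Replacing $\ga$, $\Sigma$, $\psi_s$ by $\psi_{s_0}\cdot\ga$, $\psi_{s_0}(\Sigma)$, $\psi_{s_0+s}\psi_{s_0}^{-1}$, we only need to show that $\ga\sim\psi_s\cdot\ga$ for $s$ near $0$.

We cover the support of the isotopy by finitely many Darboux boxes $B\sub S$. We choose them so small that each has the following two properties. First, by the symplectic neighbourhood theorem there is a symplectic chart, defined near $\overline B\x\overline\Delta\sub Q$, in which $S$ is given by $\{w=0\}$. Second, some linear function $x$ satisfies \eqref{eq:x} at all points of the compact set $\Sigma\cap\overline B$.

We factorize $\psi_s$ as in Lemma \ref{le:fact} and write
\[\ga_i:=(\Psi_i^s\cdots\Psi_1^s)\cdot\ga,\qquad\Sigma_i:=\Psi_i^s\cdots\Psi_1^s(\Sigma),\qquad i=0,\ldots,l.\]
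As $s\to0$, all slides $\Psi_i^s$ and their inverses tend to the identity in $C^1$. The corresponding forms \eqref{eq:area}, which do not depend on $r$, tend to $0$ uniformly. Hence for $s$ near $0$ the following holds in each box. Every $\Sigma_i$ satisfies \eqref{eq:x}, and it satisfies \eqref{eq:nondeg} for all maps $f_r$ that belong to the slides of this box or to their inverses.

We fix such an $s$. Let $\Theta_r$ and $f_r$ be as in Lemma \ref{le:coil} for the slide $\Psi_i^s$. By \eqref{eq:coil} we have $\Theta_r\ga_{i-1}=\ga_i^{f_r}$. Since $\max|f_r|\to0$, Lemma \ref{le:graph} implies that
\[D(\Theta_r\ga_{i-1},\ga_i)\to0\qquad\textrm{as }r\to0.\]
The same argument for the slide $(\Psi_i^s)^{-1}$ interchanges $\ga_{i-1}$ and $\ga_i$. Hence $\ga_{i-1}\sim\ga_i$ for every $i$, and therefore $\ga\sim\psi_s\cdot\ga$. This proves Lemma \ref{le:tang}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:coil}]
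Let $b\in C_c^\infty(B,\R)$ and $G\in C_c^\infty(\Delta,\R)$. Both functions are conserved by the flow of $(q,w)\mapsto b(q)G(w)$. The time-1 map of this Hamiltonian is therefore
\[P_{b,G}(q,w)=\big(\phi_b^{G(w)}(q),\,\phi_G^{b(q)}(w)\big).\]
For small $r$ there is $\beta\in C_c^\infty(\Delta,\R)$ that equals $1$ near $\{|w|\leq r\max|a|\}$. We define
\[G_1:=-r\beta\operatorname{Im}w,\qquad G_2:=\frac{\sigma\beta|w|^2}{2r^2},\qquad\Theta_r:=P_{\xi,G_2}\circ P_{a,G_1}.\]
The map $P_{a,G_1}$ sends $(q,0)$ to $(q,ra(q))$. Since $G_2(ra(q))=\sigma a(q)^2/2$, the map $P_{\xi,G_2}$ sends this point to $\big(\Psi(q),ra(q)e^{i\sigma\xi(q)/r^2}\big)$. As $\xi\circ\Psi=\xi$, this is \eqref{eq:coil}. Equality \eqref{eq:area} follows from the formula $(Re^{i\vartheta})^*\om_\C=R\,dR\wedge d\vartheta$ for real functions $R,\vartheta$.
\end{proof}

For Lemma \ref{le:graph} and for Theorem \ref{thm:sub} we need the following cut-off functions.

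\begin{rmk}[staircase]\label{rmk:stair}
Let $K$ be a compact subset of an $m$-dimensional Riemannian manifold without boundary, and $r>0$. There are smooth functions $\rho_0,\ldots,\rho_m\geq0$ with the following properties. Their sum $\chi$ is at most $1$ and equals $1$ near $K$. Each $\supp\rho_i$ is a finite disjoint union of compact sets of diameter at most $r$, which we call \emph{pieces}.

To see this, we choose a fine triangulation. For each $i$ the open stars of the barycentres of the $i$-simplices, taken in the barycentric subdivision, are pairwise disjoint. We use a partition of unity subordinate to these stars.

By the associated \emph{staircase} we mean the path of functions from $0$ to $\chi$ that consists of the $m+1$ \emph{steps}
\[\lambda=\rho_0+\cdots+\rho_{i-1}+s\rho_i,\qquad s\in[0,1].\]
\end{rmk}

\begin{proof}[Proof of Lemma \ref{le:graph}]
Let $X$ be the characteristic vector field of $\Sigma$ that satisfies $dx(X)=1$.

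\begin{claim}\label{claim:crit}
Let $F:B\to\C$ be smooth and $q\in\Sigma$. The tangent space $V$ of the graph of $F|_\Sigma$ at $(q,F(q))$ is not coisotropic if one of the following conditions holds:
\begin{enumerate}[(a)]
\item\label{crit:a} $\om_B+F^*\om_\C$ is nondegenerate on $T_q\Sigma\cap\ker dx$.
\item\label{crit:b} $dF(X(q))\neq0$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:crit}]
Assume that $V$ is coisotropic. Since $V$ has codimension three, the kernel of $\om|_V$ is $3$-dimensional. It meets every hyperplane of $V$ nontrivially, so (\ref{crit:a}) fails. The vector $(X(q),0)$ is symplectically orthogonal to $T_q\Sigma\x\C\supseteq V$. Hence it lies in $V$, so (\ref{crit:b}) fails.
\end{proof}

By Claim \ref{claim:crit}(\ref{crit:a}) and \eqref{eq:nondeg} we have $\ga^f\in\E$. We choose a staircase on $B$ for $K:=\supp f$ and $r$. For $\eta\in(0,r]$ and $L>0$ we define
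\[z:=\eta\,e^{iLx}:B\to\C.\]
Letting $\lambda$ run through the staircase three times, we obtain a path of maps $F$ from $0$ to $f$:
\[\textrm{(I)}\ \ F=\lambda z,\qquad\textrm{(II)}\ \ F=\chi z+\lambda f,\qquad\textrm{(III)}\ \ F=(\chi-\lambda)z+f.\]
We show that for suitable $\eta$ and $L$ Claim \ref{claim:crit} applies to each of these maps at each point of $\Sigma$.

The differential $dz$ vanishes on $\ker dx$. On $\ker dx$ we therefore have $dF=z\,d\lambda$ in (I) and $dF=df+z\,d(\chi-\lambda)$ in (III). These expressions differ from $0$ and $df$, respectively, by terms that are supported in $\supp\chi$ and bounded by a constant times $\eta$. The constant is independent of $L$ and $\lambda$. By \eqref{eq:x}, \eqref{eq:nondeg}, and compactness of $\Sigma\cap\supp\chi$, we can fix $\eta$ so small that (\ref{crit:a}) holds throughout (I) and (III), for every $L$.

Consider (II). Outside $\supp f$ we have $F=\chi z$, which is the last map in (I), so (\ref{crit:a}) holds there. Near $\supp f$ we have $\chi=1$. Hence on $\Sigma\cap\supp f$ we have
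\[|dF(X)|=\big|iLz+d(\lambda f)(X)\big|\geq L\eta-|d(\lambda f)(X)|.\]
The last term is bounded uniformly in $\lambda$. Thus for large $L$ condition (\ref{crit:b}) holds on $\Sigma\cap\supp f$.

It follows that all the embeddings $\ga^F$ lie in $\E$. The path consists of $3(2n-1)$ steps. During one step $F$ changes only on a set $\supp\rho_i$, and $|F|\leq2r$. We choose disjoint open neighbourhoods in $B$ of the pieces of $\supp\rho_i$, of diameter at most $2r$. The step is an isotopy within the product of their union with $\{|w|<3r\}$. The components of this product have Euclidean diameter less than $7r$. Since the chart is Lipschitz, the step is a link of size at most a constant times $r$. This proves Lemma \ref{le:graph}.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:sub}}

Below the middle dimension, general position produces short chains from short homotopies. This leads to the following lemma.

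\begin{lemma}[approximation of a short homotopy]\label{le:hom}
Let $K\sub U$ be subcritical and $\Gamma:K\x[0,1]\to U$ a homotopy that starts at the inclusion and has tracks of diameter less than $\eps$. For every $\de>0$ there is $\phi\in\Ham(U)$, such that
\[d(\phi,\id)\leq2n\eps,\qquad d(\phi|_K,\Gamma_1)<\de.\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:sub}]
Let $\PP_\eps$ be the set of pairs $(F,G)$ of topological embeddings $K_0\to U$ with subcritical images that are joined by a homotopy in $U$ with tracks of diameter less than $\eps/(2n)$. Condition (\ref{alt:a}) of Lemma \ref{le:alt} holds.

We check (\ref{alt:b}). Lemma \ref{le:hom} with $K:=F(K_0)$ provides $\phi\in\Ham(U)$ with $d(\phi,\id)\leq\eps$, such that $\phi F$ is as close to $G$ as we wish. The image of $\phi F$ is subcritical. Joining $G$ to $\phi F$ by short geodesics, we see that we can achieve $(G,\phi F)\in\PP_\de$.

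If the tracks of $\Gamma$ have diameter less than $\eps$, which is the case for some $\eps$, then the pair formed by the inclusion and $f$ lies in $\PP_{2n\eps}$. Theorem \ref{thm:sub} now follows from Lemma \ref{le:alt}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:hom}]
The set $K$ lies in the interior of a compact submanifold $N\sub U$ with boundary, of dimension $k\leq n-1$. Since $U$ is an absolute neighbourhood retract, we may shrink $N$ and extend $\Gamma$ to a homotopy $N\x[0,1]\to U$ that starts at the inclusion and has tracks of diameter less than $\eps$.

The normal bundle of $N$ has rank greater than $k$ and therefore a nowhere vanishing section. Hence we may approximate $\Gamma$ by a smooth map $G$ that starts at the inclusion and embeds a neighbourhood of $N\x\{0\}$. We have $2(k+1)\leq2n$. By Whitney's general position theorem (see \cite[Chapters II and III]{GG}) we may assume that $G$ is an immersion whose only multiple points are finitely many double points, with preimages in $\Int N\x(0,1)$.

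Double points occur only if $k=n-1\geq1$. Precomposing $G$ with a small diffeomorphism that fixes the boundary, we may therefore assume that all their preimages have distinct projections to $N$. We make these changes so small that the tracks of $G$ have diameter less than $\eps$ and $d(G_1|_K,\Gamma_1)<\de/2$.

We choose a smooth function $\tau:N\to(0,1)$, such that every double point has one preimage strictly below and one strictly above the graph of $\tau$. Then the maps
\[E'(p,t):=G\big(p,t\tau(p)\big),\qquad E''(p,t):=G\big(p,\tau(p)+t(1-\tau(p))\big)\]
are embeddings of $N\x[0,1]$. They have tracks of diameter less than $\eps$, and $E'_1=E''_0$.

\begin{claim}\label{claim:cyl}
For $E\in\{E',E''\}$ and every $\de'>0$ there is $\psi\in\Ham(U)$, such that $d(\psi,\id)<(k+1)\eps$ and $d(\psi E_0|_K,E_1|_K)<\de'$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:cyl}]
We choose a staircase on $\Int N$ for $K$, with pieces $Y$ so small that the sets $E(Y\x[0,1])$ have diameter less than $\eps$. Since $E$ is injective, these compact sets are disjoint for the different pieces of one function $\rho_i$. Hence they have disjoint open neighbourhoods in $U$ of diameter less than $\eps$.

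The maps $p\mapsto E(p,\lambda(p))$ are embeddings of $\Int N$. They are nowhere coisotropic, since $k<n$, and we have $k\leq2n-3$. As $\lambda$ runs through the staircase, they form a chain of $k+1$ links of size less than $\eps$. This chain leads from $E_0$ to an embedding that equals $E_1$ on $K$. Claim \ref{claim:cyl} follows from Lemma \ref{le:small} and \eqref{eq:D}.
\end{proof}

We first apply the claim to $E''$ and $\de':=\de/4$, obtaining $\psi''$. We then apply it to $E'$ and $\de':=\de/(4\operatorname{Lip}(\psi''))$, obtaining $\psi'$. The map $\phi:=\psi''\psi'$ has the required properties. This proves Lemma \ref{le:hom}.
\end{proof}

\subsection*{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:EG}]
We choose $p\in N$ with non-coisotropic tangent space. We choose a relatively compact open neighbourhood $U$ of $p$, such that $N\cap U$ is closed in $U$ and nowhere coisotropic. Since $\dim N\geq2$, there is a $1$-form $\alpha$ with compact support in $U$, such that $d\alpha|_{T_pN}\neq0$. Let $(\psi_t)$ be the flow of the vector field $Y$ defined by $\iota_Y\om=\alpha$. For all small $t>0$ the embedding $\psi_t|_{N\cap U}$ is nowhere coisotropic, and $\psi_t^*\om\neq\om$ on $T_pN$. By Theorem \ref{thm:flex} there is $h\in\Hamb(U)$ with $h=\psi_t$ on $N\cap U$. Outside $U$ both maps are the identity. Hence $h|_N=\psi_t|_N$.
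\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:germ}]
We may assume that $p_0=p_1=0$. The non-coisotropic $k$-planes form an open subset $\mathcal G$ of the Grassmannian. The $k$-planes on which $\om$ has a kernel of dimension at most one form a dense orbit of the connected group $\operatorname{Sp}(2n)$. This orbit lies in $\mathcal G$, since $2n-k\geq3$. Hence $\mathcal G$ is connected.

It follows that there are local parametrizations $g_i:(\R^k,0)\to(N_i,0)$ and a smooth path $(L_t)$ of injective linear maps from $dg_0(0)$ to $dg_1(0)$ whose images lie in $\mathcal G$. The maps
\[g_t:=L_t+(1-t)(g_0-L_0)+t(g_1-L_1)\]
satisfy $dg_t(0)=L_t$. On a small closed ball around $0$ they therefore form an isotopy of nowhere coisotropic embeddings. Theorem \ref{thm:flex} now gives the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:negl}]
Let $f:K_0\to K_1$ be the homeomorphism. We choose $\de>0$, such that $2\de$ is less than the distance from $K_0\cup K_1$ to $Z$. Let $N\supseteq K_0$ be a submanifold of dimension less than $n$ and $\widetilde f:N\to\R^{2n}$ a smooth map with $|\widetilde f-f|<\de$ on $K_0$. The image $T$ of the straight homotopy from the inclusion of $N$ to $\widetilde f$ is countably $n$-rectifiable. By Theorem \ref{thm:GZ} there is a vector $v$ with $|v|<\de$ and $(T+v)\cap Z=\emptyset$.

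For $p\in K_0$ the polygonal path through $p$, $p+v$, $\widetilde f(p)+v$, and $f(p)$ avoids $Z$. These paths form a homotopy from the inclusion to $f$. We apply Theorem \ref{thm:sub} with a bounded open set $U$ that contains its image and satisfies $\overline U\cap Z=\emptyset$.
\end{proof}

\appendix

\section{Factorization into slides}\label{sec:fact}

\begin{proof}[Proof of Lemma \ref{le:fact}]
We choose smooth functions $\rho_1,\ldots,\rho_j\geq0$, each with compact support in one of the boxes, whose sum is at most $1$ and equals $1$ on the support of the isotopy. The maps
\[F_i(q):=\psi_{s(\rho_1+\cdots+\rho_i)(q)}(q),\qquad i=0,\ldots,j,\]
tend to the identity in $C^1$ as $s\to0$. For $s$ near $0$ they are diffeomorphisms, and $\psi_s$ is the product of the maps $F_{i-1}^{-1}F_i$. The map $F_{i-1}^{-1}F_i$ is the identity outside $\supp\rho_i$. It therefore suffices to factorize a diffeomorphism $F$ of a box $B$ that is supported in a fixed closed box $B'\sub B$ and tends to the identity in $C^1$.

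For $s$ near $0$ the maps
\[G_i(q):=\big(F^1(q),\ldots,F^i(q),q^{i+1},\ldots,q^{2n-2}\big)\]
are diffeomorphisms supported in $B'$, and $F$ is a product of the maps $G_iG_{i-1}^{-1}$. Each of these changes only one coordinate. Hence we may assume that
\[F(q)=q+u(q)e,\]
where $e$ is a coordinate vector, $\supp u\sub B'$, and $u\to0$ in $C^1$.

We fix a closed box $B''\sub B$ and a smooth function $\chi:B\to[0,1]$ that is supported in $B''$ and equals $1$ near $B'$. Cutting off a linear function, we obtain $\xi\in C_c^\infty(B,\R)$ with $X_\xi=e$ near $B''$. We choose $\kappa=\kappa(s)>2\max|u|$, such that $\kappa\to0$ as $s\to0$. The function
\[b:=\sqrt{\kappa\chi^2-2u}\]
is smooth, since it equals $\sqrt{\kappa-2u}$ near $B'$ and $\sqrt\kappa\,\chi$ outside $B'$. For $s$ near $0$ the map $\Psi_+:=\id+\frac12\kappa\chi^2e$ is a diffeomorphism. So is
\[\Psi_-:=F\circ\Psi_+^{-1}=\id-\tfrac12\big(b\circ\Psi_+^{-1}\big)^2e.\]
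Both maps are supported in the convex set $B''$, on which $X_\xi=e$. Hence they are slides, with data $(\xi,\sqrt\kappa\,\chi,1)$ and $(\xi,b\circ\Psi_+^{-1},-1)$. The functions $\kappa\chi^2$ and $(\kappa\chi^2-2u)\circ\Psi_+^{-1}$ tend to $0$ in $C^1$. Since $F=\Psi_-\circ\Psi_+$, this proves Lemma \ref{le:fact}.
\end{proof}

\end{document}
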